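\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\m}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ddc}{dd^c}
\newcommand{\DD}{\m{D}^*\m{D}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Non-algebraic limits of polarised cscK manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
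We construct a family of polarised manifolds with constant scalar curvature K\"ahler (cscK) metrics whose Gromov--Hausdorff limits are not homeomorphic to any projective variety. The Hilbert polynomial is fixed, the diameters are bounded, and the volumes of balls satisfy uniform lower bounds with exponent arbitrarily close to the Euclidean one. Thus the theorem of Donaldson--Sun does not extend from K\"ahler--Einstein metrics to cscK metrics of bounded diameter.

The examples are flat fibrations over deformations of a singular cscK space whose singularities are not log terminal. We obtain cscK metrics on these deformations, with uniform estimates, from a quantitative use of the convexity of the Mabuchi functional.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,L)$ be a polarised manifold. By work of Fujiki \cite{Fuj} and Donaldson \cite{Don97}, the constant scalar curvature K\"ahler (cscK) metrics in $c_1(L)$ are the zeroes of a moment map, and this suggests that they should be governed by algebraic geometry. For the existence problem, this has now been confirmed by Boucksom--Jonsson \cite{BJ}, Darvas--Zhang \cite{DZ} and Trusiani \cite{Tru}, in terms of strengthened forms of K-stability. A second part of the picture concerns limits: when $(X,L)$ degenerates, one would like the limit of the metrics to be again an algebraic variety.

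For K\"ahler--Einstein metrics this is a theorem of Donaldson--Sun \cite{DS}. A Gromov--Hausdorff limit of polarised K\"ahler manifolds with bounded diameter and bounded Ricci curvature is homeomorphic to a normal projective variety, whose holomorphic functions are the limits of holomorphic functions along the sequence. The proof goes through a uniform lower bound for the Bergman function, Tian's \emph{partial $C^0$-estimate} \cite{Tian}. Liu--Sz\'ekelyhidi \cite{LS} showed that a lower bound on the Ricci curvature is enough.

The cscK equation gives no such bound. Donaldson \cite{Don15} studied algebraic families of cscK metrics by taking it as a hypothesis. On surfaces it can be avoided: non-collapsed limits are orbifolds \cite{TV,CW}, and Zhang--Zhou \cite{ZZ} have recently developed their algebraic theory. In any dimension, cscK metrics can degenerate by forming cusps, as they do on Riemann surfaces, but then the diameter tends to infinity. This leaves the question of whether limits of bounded diameter are algebraic.

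In this paper we show that they need not be.

\begin{theorem}\label{Thm:main}
For every $d\ge10$ there is a smooth family $(Y_t,H_t)$ of $d$-dimensional polarised manifolds over a punctured disc, with cscK metrics $\widetilde\omega_t\in c_1(H_t)$, which has the following properties.
\begin{enumerate}
\item The diameters are uniformly bounded, and for each $\epsilon>0$ there is $c_\epsilon>0$ such that every ball of radius $r\le1$ in every $Y_t$ has volume at least $c_\epsilon r^{2d+\epsilon}$. For each $1<q<\frac{d}{d-1}$, the Sobolev embedding $W^{1,2}\subset L^{2q}$ holds with a uniform constant.
\item Every sequence $t_i\to0$ has a subsequence along which $(Y_{t_i},\widetilde\omega_{t_i})$ converges in the Gromov--Hausdorff sense. No such limit is homeomorphic to a projective variety. Each limit contains a geodesic segment along which all holomorphic functions are locally constant.
\item Let $t_i\to0$ and let $H_i$ be any Hermitian holomorphic line bundles with curvature $\widetilde\omega_{t_i}$. For every $k\ge1$, the infimum over $Y_{t_i}$ of the Bergman function of $H_i^k$ tends to zero.
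\end{enumerate}
\end{theorem}

In the second item, a holomorphic function on an open subset of the limit means a locally uniform limit of holomorphic functions, as in \cite{DS}. With this structure sheaf, then, the limit is not a complex analytic space. We do not obtain the endpoint exponents $\epsilon=0$ and $q=\frac d{d-1}$ in the first item, and we do not claim that the dimension is optimal.

The manifolds $Y_t$ are flat $\bb P^1$-bundles, so they are simple instances of fibrations with an optimal symplectic connection \cite{DSek}. The analytic work takes place on the base, and is contained in the following result.

\begin{theorem}\label{Thm:base}
There are a smooth family $\m X\to\bb D$ of $\bb P^7$-bundles over the square of an elliptic curve and a globally generated line bundle $L$ on $\m X$ with the following properties. On $X_0$ the bundle $L$ is big, and its class contains a cscK metric $\omega_0$ with conical singularities along a submanifold $Z$. For small $t\ne0$ the bundle $L_t$ is ample and its class contains a cscK metric $\omega_t$. As $t\to0$, the metrics $\omega_t$ converge to $\omega_0$ smoothly away from $Z$, their potentials converge uniformly, and their volume densities stay bounded in $L^p$ for some $p>1$.
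\end{theorem}

The metric $\omega_0$ contracts a family of elliptic curves in $Z$. Hence a loop of infinite order in $\pi_1(X_t)$ shrinks to a point, although no volume is lost. We choose the flat $\bb P^1$-bundle so that its holonomy along this loop is an irrational rotation. Over the limit point the fibre is then crushed to a segment, which a projective variety cannot accommodate. This is a metric counterpart of Zariski's example \cite{Zar} of a nef and big line bundle that is not semiample.

Theorem \ref{Thm:base} is modelled on the result, considered by Sz\'ekelyhidi \cite{Sz} and proved by Ortu \cite[Theorem 1.2]{Ortu}, that a K-polystable deformation of a cscK manifold is cscK. Here the central metric is singular, and a group of symmetries plays the role of polystability. Smoothings and resolutions of singular cscK varieties have been treated by Pan--T\^o--Trusiani \cite{PTT} and Boucksom--Jonsson--Trusiani \cite{BJT}, who adapt the estimates of Chen--Cheng \cite{CC1,CC2} to log terminal singularities. Our singularities are not even rational, and the same estimates only bound the volume density by a function with poles of high order along $Z$.

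The proof overcomes this in three steps. First, we run the Chen--Cheng argument allowing errors that are powers of $\log(1/|t|)$. Second, we show that a solution lies within a positive power of $|t|$ of an explicit approximate solution. This is the main new point. We apply the convexity of the Mabuchi functional to geodesics starting from all small perturbations of the approximate solution, and deduce that the initial velocity almost lies in the kernel of the Lichnerowicz operator. Third, the polynomial gain absorbs the logarithmic loss, which gives both existence and the $L^p$ bound. No model for the metric at the smallest scales is needed.

\subsection*{Outline}
Section \ref{Sec:prelim} collects facts on the Mabuchi functional and on Monge--Amp\`ere equations in families. In Section \ref{Sec:family} we construct $\m X$, the conical metric and the approximate solutions, and we study the linearised equation. In Section \ref{Sec:proofs} we prove Theorems \ref{Thm:base} and \ref{Thm:main}. Appendix \ref{App} contains the local higher order estimates.

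\section{Preliminaries}\label{Sec:prelim}

We write $\ddc=\frac{i}{2\pi}\partial\bar\partial$, $\Ric(\omega)=-\ddc\log\omega^n$, $\Scal(\omega)=\tr_\omega\Ric(\omega)$ and $\Delta_\omega=\tr_\omega\ddc$. The average scalar curvature of a K\"ahler class is denoted by $\widehat S$.

\subsection{The Mabuchi functional}
Let $(X,\theta)$ be a compact K\"ahler manifold of dimension $n$ and volume $V=\int_X\theta^n$, and let $\Omega$ be a smooth volume form of mass one. For a bounded $\theta$-plurisubharmonic ($\theta$-psh) function $\varphi$, set $\omega_\varphi=\theta+\ddc\varphi$ and $\mu_\varphi=V^{-1}\omega_\varphi^n$. The Mabuchi functional of a K\"ahler potential $\varphi$ is
\begin{equation}\label{Eq:Mabuchi}
\m M(\varphi)=\Ent(\varphi)+\widehat S\,\m E(\varphi)-\frac1V\sum_{j=0}^{n-1}\int_X\varphi\,\Ric(\Omega)\wedge\omega_\varphi^j\wedge\theta^{n-1-j},
\end{equation}
where
\[
\Ent(\varphi)=\int_X\log\frac{\mu_\varphi}{\Omega}\,d\mu_\varphi\ge0,\qquad
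\m E(\varphi)=\frac1{(n+1)V}\sum_{j=0}^n\int_X\varphi\,\omega_\varphi^j\wedge\theta^{n-j}.
\]
Its differential is the signed measure $(\widehat S-\Scal(\omega_\varphi))\mu_\varphi$. We measure the size of a potential by
\[
\m I(\varphi)=\int_X(\sup\varphi-\varphi)\,d\mu_\varphi .
\]

Two K\"ahler potentials $\psi$ and $\varphi$ are joined by a weak geodesic $(\varphi_s)_{0\le s\le1}$ of class $C^1$ \cite{Chen00}. It is convex in $s$, and it is the largest subgeodesic with boundary values at most $\psi$ and $\varphi$. Its initial velocity $v=v(\psi,\varphi)$ satisfies
\begin{equation}\label{Eq:velocity}
\norm v_\infty\le\norm{\varphi-\psi}_\infty,\qquad \int_Xv\,d\mu_\psi=\m E(\varphi)-\m E(\psi).
\end{equation}
We use the convexity of $\m M$ in the following form \cite{Chen09,BB}:
\begin{equation}\label{Eq:convexity}
\m M(\varphi)-\m M(\psi)\ge\int_Xv(\psi,\varphi)\,\big(\widehat S-\Scal(\omega_\psi)\big)\,d\mu_\psi .
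\end{equation}
The velocity depends on the starting point in a Lipschitz way.

\begin{lemma}\label{Lem:Lipschitz}
Let $w$ be a smooth function with $\pm\ddc w\le\frac\lambda2\omega_\psi$, where $0<\lambda\le1$. Then
\[
\norm{v(\psi+w,\varphi)-v(\psi,\varphi)}_\infty\le2\lambda\norm{\varphi-\psi}_\infty+3\norm w_\infty .
\]
\end{lemma}
\begin{proof}
Let $c=\lambda\norm{\varphi-\psi}_\infty+\norm w_\infty$. The path $(1-\lambda)\varphi_s+\lambda(\psi+w/\lambda)-cs$ is a subgeodesic. It equals $\psi+w$ at $s=0$ and is at most $\varphi$ at $s=1$. Therefore $v(\psi+w,\varphi)\ge(1-\lambda)v(\psi,\varphi)-c$. Since $\psi+w-w/\lambda$ is also $\theta$-psh, we can exchange the roles of $\psi$ and $\psi+w$. We conclude by \eqref{Eq:velocity}.
\end{proof}

\subsection{The continuity path}
Fix a K\"ahler potential $\widehat\psi$, with K\"ahler form $\widehat\omega$ and measure $\widehat\mu$. The functional $\m J(\varphi)=\m E(\varphi)-\m E(\widehat\psi)-\int(\varphi-\widehat\psi)\,d\mu_\varphi$ vanishes at $\widehat\psi$ and satisfies Aubin's inequality
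\begin{equation}\label{Eq:Aubin}
\m J(\varphi)\ge\frac1{n+1}\int_X(\varphi-\widehat\psi)(d\widehat\mu-d\mu_\varphi)\ge0.
\end{equation}
For $\Lambda\ge0$, the critical points of $\m M+\Lambda\m J$ are the solutions of Chen's equation
\begin{equation}\label{Eq:path}
\Scal(\omega_\varphi)-\widehat S=\Lambda(\tr_{\omega_\varphi}\widehat\omega-n).
\end{equation}

\begin{theorem}\label{Thm:path}
The following hold on a fixed compact K\"ahler manifold.
\begin{enumerate}
\item Solutions of \eqref{Eq:path} minimise $\m M+\Lambda\m J$. For $\Lambda>0$ they are unique up to constants \cite{BB}.
\item A solution with $\Lambda>0$ extends to a smooth path of solutions for nearby values of $\Lambda$ \cite{Chen18,Has}.
\item If $\m M+\Lambda\m J\ge\m I-C$ for some constant $C$, a solution exists. Any sequence of solutions with $\sup\varphi=0$, bounded $\Lambda$ and bounded entropy has a subsequence converging smoothly to a solution \cite{CC1,CC2}.
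\end{enumerate}
\end{theorem}
In particular, every solution satisfies $\m M(\varphi)\le\m M(\widehat\psi)$.

\subsection{Uniform estimates in families}\label{Subsec:families}
Let $\m X\to\bb D$ be a smooth projective family of relative dimension $n$, with a relatively K\"ahler form $\kappa$. Let $\Omega=\Omega_t$ be the probability measure on $X_t$ proportional to $\kappa_t^n$. Let $\theta$ be a smooth closed semipositive $(1,1)$-form on $\m X$ whose restriction $\theta_t$ is K\"ahler for $t\ne0$. From now on $t\neq0$ is small, and $c$ and $C$ denote positive constants independent of $t$.

There is a constant $\varepsilon\in(0,1]$, which we fix, such that
\begin{equation}\label{Eq:Skoda}
\int_{X_t}e^{-2\varepsilon u}\,d\Omega\le C
\end{equation}
for every $\theta_t$-psh function $u$ with $\sup u=0$. Moreover Ko\l odziej's estimate is uniform in $t$: if $p>1$ and $f\Omega$ is a probability measure, the solution of $\mu_u=f\Omega$ with $\sup u=0$ is bounded in terms of $p$ and $\norm f_{L^p(\Omega)}$. For both facts see \cite{Kol,DGG}. We need three consequences.

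\begin{lemma}\label{Lem:MA}
Let $\varphi$ be a bounded $\theta_t$-psh function with $\mu_\varphi=f\Omega$, and suppose that $\norm f_{L^2}\le e^B$.
\begin{enumerate}
\item If $\chi$ is a bounded $\theta_t$-psh function and $\beta=\norm{f\mathbf 1_{\{\varphi<\chi\}}}_{L^{3/2}}\le2^{-n}$, then $\varphi\ge\chi-C(1+\osc\chi)\beta^{1/n}$.
\item $\osc\varphi\le C(1+B)$.
\item For each $\eta\in(0,1)$ we have $\osc\varphi\le C_\eta(1+\m I(\varphi))+C\eta B$, with $C$ independent of $\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the comparison and domination principles \cite{GZ}, if $\chi'$ is bounded and $\theta_t$-psh and $2\mu_\varphi\le\mu_{\chi'}$ on $\{\varphi<\chi'\}$, then $\varphi\ge\chi'$.

(1) We may assume $\beta>0$. Solve $\mu_u=(\beta^{-1}f\mathbf 1_{\{\varphi<\chi\}}+c')\Omega$ with $\sup u=0$, where $c'\in[0,1]$ normalises the mass. Then $u\ge-C$. Take $\chi'=(1-\eta)\chi+\eta(u+\inf\chi)\le\chi$ with $\eta=2\beta^{1/n}$.

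(2) Normalise $\sup\varphi=0$. By H\"older's inequality and \eqref{Eq:Skoda}, $\norm{f\mathbf 1_{\{\varphi<-s\}}}_{L^{3/2}}\le Ce^{B-\varepsilon s/3}$. Apply (1) to the constant $\chi=-C(1+B)$.

(3) With the same normalisation, let $s=(2/\eta)^n(1+\m I(\varphi))$, so that $\mu_\varphi\{\varphi<-s\}\le(\eta/2)^n$. Solve $\mu_u=((2/\eta)^nf\mathbf 1_{\{\varphi<-s\}}+c')\Omega$ with $\sup u=0$. By (2), $u\ge-CB-C_\eta$. Take $\chi'=\eta u-s$.
\end{proof}

The geometric bounds in Theorem \ref{Thm:main} will come from the theory of Guo--Phong--Song--Sturm \cite{GPSS1,GPSS2}. We use the version of Guedj--T\^o \cite{GT}, which needs no lower bound on the volume form.

\begin{theorem}\label{Thm:GPSS}
Let $\omega_t\in[\theta_t]$ be K\"ahler metrics such that $\omega_t^n/\Omega_t$ is bounded in $L^p(\Omega_t)$ for some $p>1$. Then their diameters are bounded, balls of radius $r\le1$ have volume at least $c_\epsilon r^{2n+\epsilon}$ for each $\epsilon>0$, and the embedding $W^{1,2}\subset L^{2q}$ has a uniform constant for each $1<q<\frac n{n-1}$.
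\end{theorem}

\section{A conical cscK metric and its deformations}\label{Sec:family}

From now on $n=9$ and $a=3/5$.

\subsection{The family}
Let $E$ be an elliptic curve with a line bundle $\m O(1)$ of degree $9$. Choose a general five-dimensional subspace $U^*\subset H^0(E,\m O(1))$. It embeds $E$ in the space $\bb P(U)$ of lines in $U$. Let $Q=(U\otimes\m O)/\m O(-1)$, a bundle of rank $4$.

We claim that $H^0(E,Q)$ generates the $1$-jets of $Q$ at each point $p$. By Serre duality it suffices that $U^*\otimes H^0(\m O(2p))\to H^0(\m O(1)(2p))$ be injective. A non-zero kernel means that $U^*$ contains a pencil $s\cdot H^0(\m O(2p))$ with $s\in H^0(\m O(1)(-2p))$. As $p$ and $s$ vary these pencils form a family of dimension $7$, while containing a given pencil imposes $8$ conditions on $U^*$. This proves the claim.

Let $\iota$ exchange the summands of $U\oplus U$. A linear map $A:U\oplus U\to H^0(E,Q)$ defines a morphism of bundles over $E\times E$,
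\[
(U\oplus U)\otimes\m O\to\mathrm{pr}_1^*Q\oplus\mathrm{pr}_2^*Q,\qquad \xi\mapsto\big(A(\xi)(z_1),\,A(\iota\xi)(z_2)\big).
\]
Let $A_0(\xi_1,\xi_2)$ be the section of $Q$ induced by $\xi_1$, and put $A_t=A_0+tA'$ with $A'$ general. For $t$ in a small disc $\bb D$ the morphism defined by $A_t$ is surjective. Its kernel $V_t$ has rank two, and $V_0=\m O(-1,0)\oplus\m O(0,-1)$. Put $W=U\otimes\bb C^4$ and
\[
X_t=\bb P(V_t\otimes\bb C^4)\subset E\times E\times\bb P(W\oplus W).
\]
These manifolds have dimension $9$ and form a smooth family $\m X\to\bb D$. Let $j:\m X\to\bb P(W\oplus W)$ be the projection and $L=j^*\m O(1)$. The compact group $\Gamma=U(4)\times\langle\iota\rangle$ acts on each $X_t$, where $\iota$ also exchanges $z_1$ and $z_2$.

Fix a Hermitian norm on $U$, and set
\[
\theta=j^*\ddc\log|\xi|^2,\qquad y=\frac{|\xi_1||\xi_2|}{|\xi|^2},\qquad Z=X_0\cap\{y=0\},\qquad X^\circ=X_0\setminus Z.
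\]
The submanifold $Z$ has two components, each of codimension $4$, and on $X_0$ the function $y$ is comparable to the distance from $Z$. The map $j$ embeds $X^\circ$, and on each component of $Z$ it contracts one of the two factors $E$. Orthogonal projection $V_0\to V_t$ gives $\Gamma$-equivariant diffeomorphisms $X_0\cong X_t$ over $E\times E$, which we use without further mention. Under them the complex structure and the map $j$ vary smoothly with $t$.

\begin{lemma}\label{Lem:family}
After shrinking $\bb D$, the following hold.
\begin{enumerate}
\item For $t\ne0$ the restriction of $j$ to $X_t$ is an immersion. Hence $\theta_t$ is K\"ahler and $L_t$ is ample. Its average scalar curvature is $\widehat S=54$.
\item There are no non-zero $\Gamma$-invariant holomorphic vector fields on $X_0$.
\item There are a $\Gamma$-invariant relatively K\"ahler form $\kappa$, an integer $m$ and a function $\rho\le0$, smooth on $\m X\setminus Z$, such that on each fibre
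\[
m\theta_t+\ddc\rho\ge\kappa_t\ge\pm\Ric(\kappa_t),\qquad \rho\ge C\log\max(y,|t|)-C.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $dj$ kills a non-zero tangent vector of $X_t$. Such a vector is tangent to $E\times E$, and after applying $\iota$ we may assume that its first component is non-zero. Taking a non-zero component along $\bb C^4$, we find $0\neq\xi\in U\oplus U$ such that $A_t(\xi)$ vanishes to order two at some $z_1$ and $A_t(\iota\xi)$ vanishes at some $z_2$.

If $\xi$ and $\iota\xi$ are independent, these are $12$ independent linear conditions on $A_t$, and $([\xi],z_1,z_2)$ has $11$ parameters. Otherwise the condition at $z_1$ alone gives $8$ conditions, and $([\xi],z_1)$ has $5$ parameters. So the maps $A$ for which this happens lie in a proper subvariety, which a general line through $A_0$ meets in finitely many points.

Let $N_i=\mathrm{pr}_i^*c_1(\m O(1))$. Then $-K_{X_t}=8L-4(N_1+N_2)$. The Segre class of $V_t\otimes\bb C^4$ is $(1-N_1)^{-4}(1-N_2)^{-4}$, so $L^9=16N_1N_2$ and $L^8(N_1+N_2)=8N_1N_2$. Thus $\widehat S=9(8-2)=54$.

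(2) Only finitely many translations of $E\times E$ preserve $\m O(1,-1)$, so holomorphic vector fields on $X_0$ are vertical. As $\m O(1,-1)$ and $\m O(-1,1)$ have no sections, these vector fields form the Lie algebra $(\mathfrak{gl}_4\oplus\mathfrak{gl}_4)/\bb C$. The $U(4)$-invariant ones form a line, on which $\iota$ acts by $-1$.

(3) Let $\kappa$ be the curvature of an invariant metric on a relatively ample line bundle $\m A$. Replacing $\m A$ by a multiple gives $\kappa_t\ge\pm\Ric(\kappa_t)$. The proper map $(j,t)$ is finite away from $Z$. Hence for large $m$ finitely many sections $s_i$ of $mL-\m A$ generate it on $\m X\setminus Z$. Take $\rho=\log\sum|s_i|^2-C$. The lower bound is \L ojasiewicz's inequality.
\end{proof}

We are thus in the setting of \S\ref{Subsec:families}.

\subsection{The conical metric}
The Segre embedding places $E\times\bb P^3$ in $\bb P(W)$. Its hyperplane class contains the form $\alpha=\omega_E+\omega_{FS}$, with $\omega_E$ flat. This form is the restriction of a K\"ahler form on $\bb P(W)$ in $c_1(\m O(1))$ \cite[Proposition 2.1]{CGZ}, which we may average over $U(4)$. Write the extension as $\ddc\log\norm\cdot^2$, where $\norm\cdot$ is $U(4)$-invariant, absolutely homogeneous of degree one, and smooth and positive on $W\setminus0$. Define
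\[
\Phi_0=\frac1a\log\big(\norm{\xi_1}^{2a}+\norm{\xi_2}^{2a}\big),\qquad \omega_0=j^*\ddc\Phi_0\quad\text{on }X^\circ .
\]
This is a degenerate case of the ansatz of Calabi and Koiso--Sakane \cite{KS}. Its potential with respect to $\theta_0$ is bounded, so $\mu_0=V^{-1}\omega_0^n$ is a probability measure.

\begin{lemma}\label{Lem:cone}
The form $\omega_0$ is a $\Gamma$-invariant K\"ahler metric on $X^\circ$ with the following properties.
\begin{enumerate}
\item $\Scal(\omega_0)=54$.
\item $cy^{2a}\kappa_0\le\omega_0\le Cy^{2a-2}\kappa_0$ and $cy^{-2}\Omega_0\le\mu_0\le Cy^{-2}\Omega_0$. In particular $\mu_0\{y\le\sigma\}\le C\sigma^6$.
\item For small $\sigma$, the metrics $\sigma^{-2a}\omega_0$ have uniformly bounded geometry near $\{\sigma/4\le y\le4\sigma\}$, and all derivatives of $y/\sigma$ with respect to them are uniformly bounded there.
\item Every loop in $\{\mathrm{pt}\}\times E$ lifts to loops in $X^\circ$ of arbitrarily small length.
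\end{enumerate}
\end{lemma}
\begin{proof}
The manifold $X^\circ$ is a $\bb C^*$-bundle over two copies of $E\times\bb P^3$, with forms $\alpha_1$ and $\alpha_2$. Put $s=\log(\norm{\xi_2}^2/\norm{\xi_1}^2)$, $x=e^{as}/(1+e^{as})$ and $q=x(1-x)$. Then
\begin{equation}\label{Eq:ansatz}
\omega_0=(1-x)\alpha_1+x\alpha_2+aq\,ds\wedge d^cs .
\end{equation}
So $\omega_0^9$ is a constant multiple of $q^5\alpha_1^4\wedge\alpha_2^4\wedge ds\wedge d^cs$, and
\[
\Ric(\omega_0)=4\omega_{FS,1}+4\omega_{FS,2}-\ddc\log q^5.
\]
For a function $h$ of $x$ we have $\Delta_{\omega_0}h=aq^{-4}(q^5h')'$. Since $(q^5)''=20q^3-90q^4$, we obtain
\[
\Scal(\omega_0)=\frac{12}{1-x}+\frac{12}x-\frac35\Big(\frac{20}q-90\Big)=54 .
\]

For the other claims we work near $\{\xi_2=0\}$, where $x$ is comparable to $y^{2a}$. Take coordinates $u$ on the first copy of $E\times\bb P^3$, a holomorphic lift $\xi_1(u)$, a coordinate $z_2$, and linear coordinates $\zeta\in\bb C^4$ for $\xi_2$. By \eqref{Eq:ansatz}, $\omega_0$ is uniformly equivalent to
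\[
|du|^2+y^{2a}|dz_2|^2+y^{2a-2}|d\zeta|^2 .
\]
This gives (2), because $2a+4(2a-2)=-2$. For (4), lift the loop to a loop of non-zero vectors $\xi_2$, with $u$ fixed, and multiply $\xi_2$ by $\sigma$. The result has length $O(\sigma^a)$.

Finally, substitute $u=u_0+\sigma^au'$ and $\zeta=\sigma\zeta'$. As $\sigma\to0$, the metric $\sigma^{-2a}\omega_0$ converges smoothly on compact subsets of $\{\zeta'\ne0\}$, uniformly in $u_0$. The limit is the product of a flat metric in $u'$ with a positive multiple of the cone metric $\ddc\norm{\xi_2}^{2a}$. This gives (3).
\end{proof}

\subsection{Approximate solutions}
We smooth $\Phi_0$ on the ambient projective space and then restrict to $X_t$. The Gauss equation will make it unnecessary to understand the geometry of $X_t$ near $Z$.

\begin{lemma}\label{Lem:approx}
There is $b_0>0$ such that, with $\delta=|t|^{b_0}$, each $(X_t,\theta_t)$ has a $\Gamma$-invariant K\"ahler potential $\widehat\psi$ with the following properties.
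\begin{enumerate}
\item The functions $\widehat\psi$ are uniformly Lipschitz for $\kappa_t$, and converge uniformly to the potential of $\omega_0$.
\item On $\{y\ge\delta\}$, the form $\widehat\omega$ and the complex structure of $X_t$ differ from $\omega_0$ and the complex structure of $X_0$ by $O(\delta^6)$ in $C^4(\omega_0)$.
\item $\widehat\mu-\mu_0$ has total variation $O(\delta^6)$, and $\widehat\mu\{y\le\sigma\}\le C\sigma^6$ for $\sigma\ge\delta$.
\item $\int_{X_t}|\Scal(\widehat\omega)-\widehat S|\,d\widehat\mu\le C\delta^4$ and $\m M(\widehat\psi)\le C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\widetilde\max$ be a regularised maximum, equal to the maximum when its arguments differ by at least $1$. Choose $c_0>0$ with $2ec_0|\cdot|^2\le\norm\cdot^2$. Put
\[
g_2=\widetilde\max\Big(\log\norm{\xi_2}^2,\ \log c_0\big(|\xi_2|^2+\delta^2|\xi_1|^2\big)\Big),
\]
define $g_1$ symmetrically, and let $\Phi_\delta=\frac1a\log(e^{ag_1}+e^{ag_2})$. This function is smooth on $(W\oplus W)\setminus0$. On $\{y\ge\delta\}$ it equals $\Phi_0$, and $\ddc\Phi_0$ is K\"ahler there by the ambient version of \eqref{Eq:ansatz}.

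Up to applying $\iota$, the remaining region lies in $\{|\xi_2|\le2\delta|\xi_1|\}$. Let $u$ be affine coordinates for $[\xi_1]$ and write $\xi_2=\delta\zeta$. Then
\[
\Phi_\delta=\log\norm{\xi_1(u)}^2+\tfrac1a\log\big(1+\delta^{2a}G(u,\zeta)\big),
\]
where $G$ is smooth and independent of $\delta$. The function $G$ is strictly psh in $\zeta$: the second argument of $\widetilde\max$ is strictly psh, and so is $\norm\zeta^{2a}$ away from the origin. After substituting $u=u_0+\delta^au'$, the forms $\delta^{-2a}\ddc\Phi_\delta$ converge smoothly on compact sets to a product K\"ahler metric, uniformly in $u_0$. Hence for small $\delta$ the form $\ddc\Phi_\delta$ is K\"ahler on $\bb P(W\oplus W)$, with curvature $O(\delta^{-2a})$ on $\{y\le\delta\}$. It is at most $C\max(y,\delta)^{2a-2}$ times the Fubini--Study form.

Let $\widehat\psi=(\Phi_\delta-\log|\xi|^2)\circ j$. It is a K\"ahler potential by Lemma \ref{Lem:family}, and (1) holds because $2a>1$. The differences in (2) are $O(|t|\delta^{-C})$, so (2) holds when $b_0$ is small. Both $\widehat\mu$ and $\mu_0$ have mass one, so (3) follows from (2) and Lemma \ref{Lem:cone}.

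Bisectional curvature decreases on immersed complex submanifolds. Therefore $\Scal(\widehat\omega)\le C\delta^{-2a}$ on $\{y\le\delta\}$. Elsewhere $\Scal(\widehat\omega)=\widehat S+O(\delta^6)$. So the positive part of $\Scal(\widehat\omega)-\widehat S$ has integral $O(\delta^4)$. The negative part has the same integral, since $\widehat S$ is the average.

Lastly, $\log(\widehat\mu/\Omega)\le C-C\log\max(y,\delta)$, so (3) bounds the entropy of $\widehat\psi$. The other terms of \eqref{Eq:Mabuchi} are at most $C\norm{\widehat\psi}_\infty$.
\end{proof}

\subsection{The linearised equation}
Let $\m Dw=\bar\partial\nabla^{1,0}w$, computed with $\omega_0$. Since $\omega_0$ is cscK, the real operator $\DD$, suitably normalised, is the linearisation of $-\Scal$. We show that it can be inverted approximately by functions supported away from $Z$. The $C^k$ norms below refer to $\kappa_0$, and $\bar f=\int f\,d\mu_0$.

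\begin{proposition}\label{Prop:linear}
Let $f\in C^\infty(X_0)$ be $\Gamma$-invariant and let $\sigma>0$ be small. There is a smooth $\Gamma$-invariant function $w$, supported in $\{y\ge\sigma\}$, such that
\[
\norm{\DD w-(f-\bar f)}_{L^1(\mu_0)}\le C\sigma^a\norm f_{\infty},\qquad \norm w_{C^4}\le\sigma^{-C}\norm f_{C^1}.
\]
\end{proposition}
\begin{proof}
We first prove that every $\Gamma$-invariant $h\in C_c^\infty(X^\circ)$ satisfies
\begin{equation}\label{Eq:gap}
\norm{h-\bar h}_{L^2(\mu_0)}\le C\norm{\m Dh}_{L^2(\omega_0)}.
\end{equation}
The gradient $\tau=\nabla^{1,0}h$ is a smooth $\Gamma$-invariant vector field on the compact manifold $X_0$. By Lemma \ref{Lem:family}(2), the elliptic estimate for $\bar\partial$ reads $\norm\tau_{W^{1,2}(\kappa_0)}\le C\norm{\bar\partial\tau}_{L^2(\kappa_0)}$. Lemma \ref{Lem:cone}(2) gives
\[
|\bar\partial\tau|^2_{\kappa_0}\Omega_0\le Cy^{-2}|\m Dh|_{\omega_0}^2\Omega_0\le C|\m Dh|^2_{\omega_0}\mu_0,\qquad |dh|_{\kappa_0}\le Cy^{-1}|\tau|_{\kappa_0}.
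\]
As $Z$ has real codimension $8$, Hardy's inequality says that multiplication by $y^{-1}$ is bounded from $W^{1,2}(\kappa_0)$ to $L^2(\kappa_0)$. Applying it to $\tau$ gives $\norm{dh}_{L^2(\kappa_0)}\le C\norm{\m Dh}_{L^2(\omega_0)}$. Applying it to $h-\int h\,d\Omega_0$, together with the Poincar\'e inequality, gives \eqref{Eq:gap}.

By \eqref{Eq:gap} and the Riesz representation theorem, there is an invariant function $u$ with $\norm u_{L^2(\mu_0)}\le C\norm f_\infty$ which solves $\DD u=f-\bar f$ when tested against invariant functions in $C_c^\infty(X^\circ)$. Averaging over $\Gamma$ shows that the same holds for all test functions. So $u$ is a smooth solution on $X^\circ$.

Let $\chi$ be a cut-off function of $y/\sigma$, equal to $0$ for $y\le\sigma$ and to $1$ for $y\ge2\sigma$, and put $w=\chi u$. Then
\[
\DD w-(f-\bar f)=(\chi-1)(f-\bar f)+[\DD,\chi]u .
\]
By Lemma \ref{Lem:cone}(3), interior elliptic estimates apply at the scale $\sigma^a$. They bound the $L^2(\mu_0)$ norm of the right-hand side by $C\sigma^{-4a}\norm f_\infty$. Its support has measure $O(\sigma^6)=O(\sigma^{10a})$, so the Cauchy--Schwarz inequality gives the first estimate. The second follows from interior Schauder estimates at the scales $y^a\ge c\sigma^a$.
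\end{proof}

\section{Existence of the metrics and their limits}\label{Sec:proofs}

We now consider \eqref{Eq:path} on $X_t$, with $\widehat\psi$ given by Lemma \ref{Lem:approx}. We write $\ell=\log(1/|t|)$ and $\mu_\varphi=e^F\Omega$.

\subsection{Estimates with logarithmic loss}
Suppose that $\sup\varphi=0$. Insert $\Ric(\Omega)\ge-m\theta_t-\ddc\rho$ into \eqref{Eq:Mabuchi} and integrate by parts. Since $-C\ell\le\rho\le0$, we find
\begin{equation}\label{Eq:lower}
\m M(\varphi)\ge\Ent(\varphi)-C\m I(\varphi)+\frac1V\int_{X_t}\rho\,(\omega_\varphi^n-\theta_t^n)\ge\Ent(\varphi)-C\m I(\varphi)-C\ell .
\end{equation}
The next proof uses the auxiliary Monge--Amp\`ere equation of Chen--Cheng \cite{CC1}, combined with pluripotential estimates in the spirit of \cite{PTT}.

\begin{proposition}\label{Prop:crude}
Fix $\Lambda_0>0$, and let $\varphi$ solve \eqref{Eq:path} with $0\le\Lambda\le\Lambda_0$ and $\sup\varphi=0$. Define $u$ by
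\[
\mu_u=A^{-1}\sqrt{1+F^2}\,\mu_\varphi,\qquad\sup u=0,
\]
where $A$ is the normalising constant. Then, with $\lambda=m+\Lambda_0+1$,
\begin{equation}\label{Eq:F}
F\le C(1+\Ent(\varphi))+\lambda\norm\varphi_\infty-\rho-\varepsilon u .
\end{equation}
If moreover $\m I(\varphi)\le\ell^2$, then $\Ent(\varphi)$, $\norm\varphi_\infty$ and $\log\norm{e^F}_{L^2(\Omega)}$ are at most $C\ell^2$.
\end{proposition}
\begin{proof}
The function $u$ is smooth by Yau's theorem, and $A\le\Ent(\varphi)+2$. Write $\omega=\omega_\varphi$. Equation \eqref{Eq:path} says that
\[
\Delta_\omega F=\tr_\omega\big(\Ric(\Omega)-\Lambda\widehat\omega\big)+\Lambda n-\widehat S.
\]
Let $G=F+\rho+\Lambda\widehat\psi+\varepsilon u-\lambda\varphi$. By Lemma \ref{Lem:family}(3) and the arithmetic-geometric mean inequality,
\[
\Delta_\omega G\ge(\lambda-m-\Lambda-\varepsilon)\tr_\omega\theta_t+\varepsilon\tr_\omega\omega_u-C\ge\varepsilon n\big(A^{-1}\sqrt{1+F^2}\big)^{1/n}-C .
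\]
At a maximum point of $G$ we therefore have $F\le CA$. As $\rho\le0$ and $u\le0$, it follows that $G\le CA+\lambda\norm\varphi_\infty$ everywhere. This gives \eqref{Eq:F}.

Now let $\m I(\varphi)\le\ell^2$. Since $\m M(\varphi)\le\m M(\widehat\psi)\le C$, the inequality \eqref{Eq:lower} gives $\Ent(\varphi)\le C\ell^2$. By \eqref{Eq:F} and \eqref{Eq:Skoda}, $\log\norm{e^F}_{L^2}\le C\ell^2+\lambda\norm\varphi_\infty$. Lemma \ref{Lem:MA}(3), for a small fixed $\eta$, then yields $\norm\varphi_\infty\le C\ell^2+\frac12\norm\varphi_\infty$.
\end{proof}

\subsection{Stability of the approximate solution}
The following is the central estimate of the paper.

\begin{proposition}\label{Prop:close}
There is $b>0$ with the following property. Fix $\Lambda_0>0$ and let $t$ be sufficiently small. If $\varphi$ is a $\Gamma$-invariant solution of \eqref{Eq:path} with $0\le\Lambda\le\Lambda_0$ and $\m I(\varphi)\le\ell^2$, then $\osc(\varphi-\widehat\psi)\le|t|^b$.
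\end{proposition}
\begin{proof}
Add a constant to $\varphi$ so that $\m E(\varphi)=\m E(\widehat\psi)$. By Proposition \ref{Prop:crude}, $K=1+\norm{\varphi-\widehat\psi}_\infty$ is at most $C\ell^2$. Let $\varphi_s$ be the geodesic from $\widehat\psi$ to $\varphi$. Its initial velocity $v$ is $\Gamma$-invariant, with $|v|\le K$ and $\int v\,d\widehat\mu=0$.

\smallskip
\emph{Step 1: the velocity is weakly small.}
Let $w$ be smooth and supported in $\{y\ge\sigma\}$, where $2\delta\le\sigma\le1/2$. Put $N=\sigma^{-C_1}\norm w_{C^4}$, with $C_1$ a large constant. For $|\eta|N\le1$ the function $\psi_\eta=\widehat\psi+\eta w$ is a K\"ahler potential. Let $\nu_\eta=(\widehat S-\Scal(\omega_{\psi_\eta}))\mu_{\psi_\eta}$. Taylor expansion in $\eta$ and Lemma \ref{Lem:approx}(2),(4) give
\[
\nu_\eta=\eta\,(\DD w)\,\mu_0+O(\delta+\eta^2N^2)
\]
in total variation. In particular $\nu_\eta$ has total variation $O(\delta+|\eta|N)$. By \eqref{Eq:convexity} and the inequality $\m M(\varphi)\le\m M(\widehat\psi)$,
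\[
\int v(\psi_\eta,\varphi)\,d\nu_\eta\le\m M(\widehat\psi)-\m M(\psi_\eta)=-\int_0^\eta\!\!\int w\,d\nu_{\eta'}\,d\eta'\le C|\eta|N(\delta+|\eta|N).
\]
Lemma \ref{Lem:Lipschitz} shows that $|v(\psi_\eta,\varphi)-v|\le CK|\eta|N$. Combining these estimates,
\[
\eta\int v\,\DD w\,d\mu_0\le CK(\delta+\eta^2N^2).
\]
The two choices $\eta=\pm\delta^{1/2}/N$ give $|\int v\,\DD w\,d\mu_0|\le CK\delta^{1/2}N$.

Given an invariant function $f$, we take $w$ from Proposition \ref{Prop:linear}. Since $|\int v\,d\mu_0|\le CK\delta^6$, we get
\[
\Big|\int vf\,d\mu_0\Big|\le CK\big(\sigma^a+\delta^{1/2}\sigma^{-C}\big)\norm f_{C^1}.
\]
Choose $\sigma$ to be a small power of $\delta$, and recall that $K\le C\ell^2$. We obtain $b_1>0$ such that
\begin{equation}\label{Eq:weak}
\Big|\int vf\,d\mu_0\Big|\le|t|^{b_1}\norm f_{C^1}.
\end{equation}
By averaging over $\Gamma$, this holds for every smooth $f$.

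\smallskip
\emph{Step 2: a lower bound for $\varphi-\widehat\psi$.}
Let $h=|t|^{b_1/(2n+3)}$. Apply \eqref{Eq:weak} to a bump function $f\ge0$ supported in a $\kappa_t$-ball of radius $h$, with $\norm f_{C^1}\le C/h$ and $\int f\,d\mu_0\ge ch^{2n}$. It shows that every such ball contains a point $p$ with $v(p)\ge-h$.

Consider the Legendre transform
\[
P=\inf_{0<s<1}(\varphi_s+hs),
\]
as in \cite{RWN}. It is $\theta_t$-psh by Kiselman's minimum principle, and $P\le\min(\widehat\psi,\varphi+h)$. Convexity in $s$ gives $P(p)=\widehat\psi(p)$ whenever $v(p)\ge-h$.

Near such a point, let $g$ be a smooth local potential for $\theta_t$ with bounded gradient. The function $P+g-(\widehat\psi+g)(p)$ is psh and vanishes at $p$. As $\widehat\psi$ is uniformly Lipschitz, this function is bounded above by $O(h)$ on any coordinate ball of radius $O(h)$ about $p$. Now a psh function $\phi\le1$ on the unit ball with $\phi(0)=0$ satisfies $\int_{B_{1/2}}e^{-\phi}\le C$ \cite[\S4.4]{Hor}. After rescaling, we find
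\[
\int_{B(p,2h)}e^{c(\widehat\psi-P)/h}\,d\Omega\le Ch^{2n}.
\]
We can cover $X_t$ by $O(h^{-2n})$ of these balls. Hence $\int e^{c(\widehat\psi-\varphi)/h}\,d\Omega\le C$, and so
\[
\Omega\{\varphi<\widehat\psi-\sqrt h\}\le Ce^{-c/\sqrt h}.
\]
By Proposition \ref{Prop:crude} and H\"older's inequality, the $L^{3/2}$ norm of $e^F$ on this set is at most $\exp(C\ell^2-c/\sqrt h)$. This is smaller than any power of $|t|$. Lemma \ref{Lem:MA}(1) now gives $\varphi\ge\widehat\psi-2\sqrt h$.

\smallskip
\emph{Step 3: an upper bound.}
The function $\varphi-\widehat\psi+2\sqrt h$ is non-negative, so
\[
\frac1{n+1}\int(\varphi-\widehat\psi+2\sqrt h)\,d\widehat\mu\le\m E(\varphi+2\sqrt h)-\m E(\widehat\psi)=2\sqrt h .
\]
We have $\Omega\le C\widehat\mu$ on $\{y\ge\delta\}$, and therefore $\norm{\varphi-\widehat\psi}_{L^1(\Omega)}\le C(\sqrt h+K\delta)$. The sub-mean value inequality on balls of small radius $r$ gives
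\[
\sup(\varphi-\widehat\psi)\le Cr+Cr^{-2n}(\sqrt h+K\delta).
\]
We conclude by taking $r$ to be a small power of $|t|$.
\end{proof}

\subsection{The cscK metrics}

\begin{proof}[Proof of Theorem \ref{Thm:base}]
Let $\sup\varphi=0$. Since $\widehat\psi$ is uniformly bounded, integration by parts and \eqref{Eq:Skoda} give $\int\varphi\,d\widehat\mu\ge V^{-1}\int\varphi\,\theta_t^n-n\osc\widehat\psi\ge-C$. So \eqref{Eq:Aubin} implies $\m J\ge\frac1{n+1}\m I-C$. By \eqref{Eq:lower} we can fix $\Lambda_0$, independent of $t$, such that
\[
\m M+\Lambda_0\m J\ge\m I-C\ell .
\]

Fix a small $t\ne0$. Let $\m S$ be the set of $\Lambda\in[0,\Lambda_0]$ for which \eqref{Eq:path} has a $\Gamma$-invariant solution with $\m I\le\ell^2$. We apply Theorem \ref{Thm:path}, noting that solutions with $\Lambda>0$ are invariant by uniqueness. A solution exists for $\Lambda_0$, and as a minimiser it satisfies $\m I\le\m M(\widehat\psi)+C\ell\le\ell^2$. So $\Lambda_0\in\m S$. The entropy bound of Proposition \ref{Prop:crude} shows that $\m S$ is closed. By Proposition \ref{Prop:close}, the inequality $\m I\le\ell^2$ improves to $\m I\le C$, so $\m S\setminus\{0\}$ is open in $(0,\Lambda_0]$. Thus $0\in\m S$, and we obtain a cscK metric $\omega_t=\omega_\varphi$ with
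\begin{equation}\label{Eq:close}
\osc(\varphi-\widehat\psi)\le|t|^b .
\end{equation}
In particular, suitably normalised potentials converge uniformly to that of $\omega_0$.

We next bound the density. By \eqref{Eq:close}, $\varphi$ is uniformly bounded. Then \eqref{Eq:Mabuchi} and $\m M(\varphi)\le C$ show that the entropy is uniformly bounded too. With $y_t=\max(y,|t|)$, the estimate \eqref{Eq:F} becomes
\begin{equation}\label{Eq:density}
e^F\le Cy_t^{-C_2}e^{-\varepsilon u}.
\end{equation}

The function $\log y^2$ is $2\theta_t$-psh. For $\sigma>0$, the function
\[
\chi=\max(\log y^2,\log\sigma^2+1)-\max(\log y^2,\log\sigma^2)
\]
is therefore a difference of bounded $2\theta_t$-psh functions. It takes values in $[0,1]$, equals $1$ on $\{y\le\sigma\}$ and vanishes on $\{y\ge2\sigma\}$. Integration by parts gives
\[
\Big|\int\chi\,(d\mu_\varphi-d\widehat\mu)\Big|=\frac1V\Big|\sum_{i=0}^{n-1}\int(\varphi-\widehat\psi)\,\ddc\chi\wedge\omega_\varphi^i\wedge\widehat\omega^{n-1-i}\Big|\le2n\osc(\varphi-\widehat\psi).
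\]
Hence $\mu_\varphi\{y\le\sigma\}\le C(\sigma^6+\delta^6+|t|^b)$, by Lemma \ref{Lem:approx}(3). For $|t|\le\sigma\le1$ this is bounded by $C\sigma^{c}$. Consequently $\int y_t^{-\beta}\,d\mu_\varphi\le C$ for some $\beta>0$. Choose $\eta\in(0,1)$ with $2C_2\eta\le\beta(1-\eta)$. Applying \eqref{Eq:density} to the factor $e^{2\eta F}$, and then H\"older's inequality, we get
\[
\int e^{(1+\eta)F}\,d\Omega\le C\Big(\int y_t^{-\beta}e^F\,d\Omega\Big)^{1-\eta}\Big(\int e^{-2\varepsilon u}\,d\Omega\Big)^{\eta}\le C .
\]
This is the required $L^p$ bound.

Finally, Proposition \ref{Prop:local} bounds all derivatives of $\varphi$ on compact subsets of $X^\circ$. So the convergence is smooth there.
\end{proof}

\subsection{The Gromov--Hausdorff limit}
Let $\m N$ be a flat unitary line bundle on the second factor $E$ whose holonomy along some loop $\gamma$ has infinite order. For $d\ge10$ put
\[
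B_t=X_t\times\bb P^{d-10},\qquad Y_t=\bb P(\m O\oplus\m N)\to B_t .
\]
The flat structure identifies $Y_t$ locally with $X_t\times\bb P^{d-10}\times\bb P^1$, and the transition maps are rotations of $\bb P^1$. So the sum of $\omega_t$ and the two Fubini--Study forms is a well-defined cscK metric $\widetilde\omega_t$. It is the curvature of the line bundle $H_t=L_t+\m O_{\bb P^{d-10}}(1)+\m O_{Y_t/B_t}(1)$, which is thus ample for $t\ne0$. The family and the line bundle extend smoothly over $t=0$. Let $Y^\circ\subset Y_0$ be the preimage of $X^\circ$.

\begin{proof}[Proof of Theorem \ref{Thm:main}]
(1) The volume density of $\widetilde\omega_t$ is the pull-back of that of $\omega_t$. So the claim follows from Theorems \ref{Thm:base} and \ref{Thm:GPSS}.

\smallskip
(2) The total volume is fixed, so (1) and Gromov's theorem give precompactness. Let $Y_\infty$ be the limit of a sequence $Y_i=Y_{t_i}$. The metrics converge smoothly on compact subsets of $Y^\circ$, so $Y^\circ$ is an open subset of $Y_\infty$. It is dense, because it carries the full volume and the volumes of balls are bounded below.

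We first find the segment. By Lemma \ref{Lem:cone}(4) and smooth convergence, there are points $p_i\in B_{t_i}$ and loops based at $p_i$ which lift $\gamma$ and whose lengths tend to zero. Let $e_i:\bb P^1\to Y_i$ be the inclusion of the fibre over $p_i$. These maps are $1$-Lipschitz, so a subsequence converges uniformly to a map $e:\bb P^1\to Y_\infty$. The horizontal lifts of the loops join each point $e_i(z)$ to $e_i(Rz)$, where $R$ is a fixed irrational rotation. Hence $e\circ R=e$, and by continuity $e$ is invariant under all rotations about the same axis.

The fibrewise distance from the zero section is a $1$-Lipschitz function on $Y_i$. So $e$ maps each meridian isometrically, and its image is a geodesic segment. If $f$ is a holomorphic function on an open subset of $Y_\infty$, then $f\circ e$ is holomorphic and rotation invariant. Thus $f$ is locally constant along the segment.

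Suppose now that $Y_\infty$ is homeomorphic to a projective variety. This variety contains the connected manifold $Y^\circ$ as a dense open subset, so it is irreducible of dimension $d$. Its hyperplane class $\alpha\in H^2(Y_\infty,\bb Q)$ satisfies $\alpha^d\ne0$.

The variety is triangulable, hence a neighbourhood retract in some Euclidean space. Using partitions of unity and the retraction, we can take the Gromov--Hausdorff approximations $f_i:Y_i\to Y_\infty$ to be continuous. Choose a small coordinate ball in $Y^\circ$ which lies in the smooth locus of the variety. For large $i$, the map $f_i$ is uniformly close to the identity on this ball and sends its complement away from its centre. So $f_i$ has degree $\pm1$, and $(f_i^*\alpha)^d\ne0$.

On the other hand $f_i\circ e_i$ converges uniformly to $e$, so it is homotopic to $e$ for large $i$. The map $e$ factors through a segment. Therefore $f_i^*\alpha$ vanishes on the fibres of $Y_i\to B_{t_i}$. By the Leray--Hirsch theorem it is pulled back from $B_{t_i}$, which has complex dimension $d-1$. So $(f_i^*\alpha)^d=0$, a contradiction.

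\smallskip
(3) It suffices to prove the claim along a subsequence of any given sequence. We have $H_i=H_{t_i}\otimes\m P_i$ with $\m P_i$ flat and unitary. Since $\pi_1(Y_t)=\pi_1(E\times E)$, the bundles $\m P_i$ come from $E\times E$, and we may assume that they converge to some $\m P$.

Let $C\subset Z$ be an elliptic curve contracted by $j$ which maps isomorphically onto the second factor $E$. It has two lifts to $Y_0$, lying in the two flat sections over a fixed point of $\bb P^{d-10}$. The restrictions of $(H_0\otimes\m P)^k$ to these lifts have degree zero and differ by $\m N^{\pm k}$. So one of them is non-trivial, and every section of $(H_0\otimes\m P)^k$ vanishes on the corresponding lift. Fix a point $p$ of that lift.

The Bergman function at $p$ is the supremum of $|s(p)|^2/\norm s^2_{L^2}$ over non-zero holomorphic sections $s$. Let $s_i$ be sections of $H_i^k$ with $\sup|s_i|=1$. The potentials of the Hermitian metrics converge uniformly. So, by Montel's theorem, a subsequence of the $s_i$ converges uniformly to a non-zero holomorphic section of $(H_0\otimes\m P)^k$. Along it $|s_i(p)|\to0$, while $\norm{s_i}_{L^2}$ is bounded away from zero by smooth convergence on $Y^\circ$. Hence the Bergman function at $p$ tends to zero.
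\end{proof}

\begin{remark}
By \cite{LS}, the Ricci curvature of $\widetilde\omega_t$ cannot be bounded below. This is visible in the proof of Lemma \ref{Lem:cone}: along the contracted elliptic curves, the Ricci curvature of $\omega_0$ is negative, of the order of the inverse square of the distance to the singular set.
\end{remark}

\appendix
\section{Local higher order estimates}\label{App}

We adapt the integral Laplacian estimate of Chen--Cheng \cite{CC1} by inserting the barrier $\rho$, as is done in other degenerate settings in \cite{PTT,BJT}.

\begin{proposition}\label{Prop:local}
Let $\omega=\theta_t+\ddc\varphi$ be cscK metrics on $X_t$, with $\sup\varphi=0$, whose densities $e^F$ are uniformly bounded in $L^{1+\eta}$ for some $\eta>0$. Then on each compact subset of $X^\circ$ the metrics $\omega$ are uniformly equivalent to $\kappa_t$, and all derivatives of $\varphi$ are uniformly bounded.
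\end{proposition}
\begin{proof}
The entropy is bounded. By Ko\l odziej's estimate, so are $\varphi$ and the function $u$ of Proposition \ref{Prop:crude}. Hence $F\le C-\rho$ by \eqref{Eq:F}.

Write $\kappa=\kappa_t$ and $\chi=m\varphi-\rho$. Then $\chi\ge-C$ and $\ddc\chi\le m\omega-\kappa$. The cscK equation gives $|\Delta_\omega F|\le\tr_\omega\kappa+C$, so $\Delta_\omega(F+2\chi)\le C-\tr_\omega\kappa$. At a minimum point of $F+2\chi$ we have $\tr_\omega\kappa\le C$, and hence $F\ge-C$. Thus $F+2\chi\ge-C$ everywhere. In particular $F$ is uniformly bounded on compact subsets of $X^\circ$.

Let $T=\tr_\kappa\omega$. The Aubin--Yau inequality reads $\Delta_\omega\log T\ge T^{-1}\Delta_\kappa F-C_0\tr_\omega\kappa$. Fix $p\ge2$, let constants depend on $p$, and put
\[
\lambda=C_0+2,\qquad \Theta=e^{-(p+1)(F+\lambda\chi)}\,T,\qquad G=-pF-(p+1)\lambda\chi .
\]
Then $G\le C$, $\Theta e^F=Te^G$, and $\Delta_\omega\log\Theta\ge T^{-1}\Delta_\kappa F+\tr_\omega\kappa-C$. Integrating against $\Theta^p\mu_\varphi$ gives
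\begin{equation}\label{Eq:integral}
-p\int\Theta^p|\nabla\log\Theta|_\omega^2\,d\mu_\varphi\ge\int\Theta^{p-1}e^G\Delta_\kappa F\,d\Omega+\int\Theta^p(\tr_\omega\kappa-C)\,d\mu_\varphi .
\end{equation}
We have $p\Delta_\kappa F\ge-\Delta_\kappa G-CT$. Using $|\cdot|_\kappa^2\le T|\cdot|_\omega^2$ on covectors, we also have
\begin{align*}
-\int\Theta^{p-1}e^G\Delta_\kappa G\,d\Omega&=\int\Theta^{p-1}e^G\big(|\nabla G|_\kappa^2+(p-1)\langle\nabla\log\Theta,\nabla G\rangle_\kappa\big)\,d\Omega\\
&\ge-\frac{p^2}4\int\Theta^p|\nabla\log\Theta|^2_\omega\,d\mu_\varphi .
\end{align*}
So \eqref{Eq:integral} yields $\int\Theta^p(\tr_\omega\kappa-C_3)\,d\mu_\varphi\le0$ for some constant $C_3$. Where $\tr_\omega\kappa\le C_3+1$ we have $T\le Ce^F(\tr_\omega\kappa)^{n-1}\le Ce^F$, and hence $\Theta\le Ce^G\le C$. It follows that $\int\Theta^p\,d\mu_\varphi\le C$.

Therefore $T$ and $\tr_\omega\kappa\le Ce^{-F}T^{n-1}$ are bounded in every $L^p$ on compact subsets of $X^\circ$. The interior estimate of Chen--Cheng \cite[Proposition 6.1 of the arXiv version]{CC1} states the following: for a cscK metric on a ball in $\bb C^n$, bounds for these two traces in $L^p$ with $p>3n(n-1)$ give, on a smaller ball, uniform equivalence with the Euclidean metric and a bound for $|\nabla F|$. The Evans--Krylov and Schauder estimates then control all higher derivatives.
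\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} R.~Berman and B.~Berndtsson, Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics, \emph{J. Amer. Math. Soc.} 30 (2017).
\bibitem{BJ} S.~Boucksom and M.~Jonsson, On the Yau--Tian--Donaldson conjecture for weighted cscK metrics, arXiv:2509.15016.
\bibitem{BJT} S.~Boucksom, M.~Jonsson and A.~Trusiani, Weighted extremal K\"ahler metrics on resolutions of singularities, preprint (2024).
\bibitem{Chen00} X.~Chen, The space of K\"ahler metrics, \emph{J. Differential Geom.} 56 (2000).
\bibitem{Chen09} X.~Chen, Space of K\"ahler metrics III: on the lower bound of the Calabi energy and geodesic distance, \emph{Invent. Math.} 175 (2009).
\bibitem{Chen18} X.~Chen, On the existence of constant scalar curvature K\"ahler metric: a new perspective, \emph{Ann. Math. Qu\'e.} 42 (2018).
\bibitem{CC1} X.~Chen and J.~Cheng, On the constant scalar curvature K\"ahler metrics (I): a priori estimates, \emph{J. Amer. Math. Soc.} 34 (2021); arXiv:1712.06697.
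\bibitem{CC2} X.~Chen and J.~Cheng, On the constant scalar curvature K\"ahler metrics (II): existence results, \emph{J. Amer. Math. Soc.} 34 (2021).
\bibitem{CW} X.~Chen and B.~Weber, Moduli spaces of critical Riemannian metrics with $L^{n/2}$ norm curvature bounds, \emph{Adv. Math.} 226 (2011).
\bibitem{CGZ} D.~Coman, V.~Guedj and A.~Zeriahi, Extension of plurisubharmonic functions with growth control, \emph{J. Reine Angew. Math.} 676 (2013).
\bibitem{DZ} T.~Darvas and K.~Zhang, A YTD correspondence for constant scalar curvature metrics, preprint (2025).
\bibitem{DSek} R.~Dervan and L.~M.~Sektnan, Optimal symplectic connections on holomorphic submersions, \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{DGG} E.~Di~Nezza, V.~Guedj and H.~Guenancia, Families of K\"ahler--Einstein metrics, \emph{J. Eur. Math. Soc.} 25 (2023).
\bibitem{Don97} S.~K.~Donaldson, Remarks on gauge theory, complex geometry and 4-manifold topology, in \emph{Fields Medallists' Lectures}, World Scientific, 1997.
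\bibitem{Don15} S.~K.~Donaldson, Algebraic families of constant scalar curvature K\"ahler metrics, \emph{Surv. Differ. Geom.} 19 (2015).
\bibitem{DS} S.~K.~Donaldson and S.~Sun, Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry, \emph{Acta Math.} 213 (2014).
\bibitem{Fuj} A.~Fujiki, Moduli space of polarized algebraic manifolds and K\"ahler metrics, \emph{Sugaku Expositions} 5 (1992).
\bibitem{GT} V.~Guedj and T.~D.~T\^o, K\"ahler families of Green's functions, \emph{J. \'Ec. polytech. Math.} 12 (2025).
\bibitem{GZ} V.~Guedj and A.~Zeriahi, \emph{Degenerate complex Monge--Amp\`ere equations}, EMS, 2017.
\bibitem{GPSS1} B.~Guo, D.~H.~Phong, J.~Song and J.~Sturm, Diameter estimates in K\"ahler geometry, \emph{Comm. Pure Appl. Math.} 77 (2024).
\bibitem{GPSS2} B.~Guo, D.~H.~Phong, J.~Song and J.~Sturm, Sobolev inequalities on K\"ahler spaces, arXiv:2311.00221.
\bibitem{Has} Y.~Hashimoto, Existence of twisted constant scalar curvature K\"ahler metrics with a large twist, \emph{Math. Z.} 292 (2019).
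\bibitem{Hor} L.~H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.
\bibitem{KS} N.~Koiso and Y.~Sakane, Non-homogeneous K\"ahler--Einstein metrics on compact complex manifolds, in \emph{Lecture Notes in Math.} 1201, Springer, 1986.
\bibitem{Kol} S.~Ko\l odziej, The complex Monge--Amp\`ere equation, \emph{Acta Math.} 180 (1998).
\bibitem{LS} G.~Liu and G.~Sz\'ekelyhidi, Gromov--Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below, \emph{Geom. Funct. Anal.} 32 (2022).
\bibitem{Ortu} A.~Ortu, Moment maps and stability of holomorphic submersions, arXiv:2407.03246.
\bibitem{PTT} C.-M.~Pan, T.~D.~T\^o and A.~Trusiani, Singular cscK metrics on smoothable varieties, preprint (2023).
\bibitem{RWN} J.~Ross and D.~Witt Nystr\"om, Analytic test configurations and geodesic rays, \emph{J. Symplectic Geom.} 12 (2014).
\bibitem{Sz} G.~Sz\'ekelyhidi, The K\"ahler--Ricci flow and K-polystability, \emph{Amer. J. Math.} 132 (2010).
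\bibitem{Tian} G.~Tian, On Calabi's conjecture for complex surfaces with positive first Chern class, \emph{Invent. Math.} 101 (1990).
\bibitem{TV} G.~Tian and J.~Viaclovsky, Moduli spaces of critical Riemannian metrics in dimension four, \emph{Adv. Math.} 196 (2005).
\bibitem{Tru} A.~Trusiani, A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations, arXiv:2605.30063.
\bibitem{Zar} O.~Zariski, The theorem of Riemann--Roch for high multiples of an effective divisor on an algebraic surface, \emph{Ann. of Math.} 76 (1962).
\bibitem{ZZ} J.~Zhang and K.~Zhou, On the geometry of non-collapsed polarized cscK surfaces, arXiv:2606.02816.
\end{thebibliography}

\end{document}
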